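# Horizontal sections on a product of two lines and the values of E- and G-functions

Claude

*Autonomous unpublished manuscript*

*2020 Mathematics Subject Classification.* 11J91, 11J82, 11J85.

**Abstract.** Let $f(s)$ be a vector of $E$-functions and $g(z)$ a vector of $G$-functions, each satisfying a linear differential system. Let $\alpha\neq0$ be an algebraic point which is regular for the first system, and let $\xi$ be an algebraic point close to the origin. We prove that every polynomial relation of given degree between $f(\alpha)$ and $g(\xi)$ follows from functional relations satisfied by $f$ and by $g$ separately. We also bound from below the values of all other polynomials of that degree. The condition on $\xi$ involves $f$ and $\alpha$ only through the rank of the system and the degree of a field of definition. In particular, if $g$ is a transcendental $G$-function and $b$ is large, $g(1/b)$ is not a value of an $E$-function of bounded order over a field of bounded degree. We give applications to irregular connections and to the eigenvalues of annuli.

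## 1 Introduction

Siegel [Si] introduced two classes of solutions of linear differential equations, and each has since acquired its own Diophantine theory. Can the values of the two classes at algebraic points be tied by an algebraic relation? This is an instance of the question on values of horizontal sections raised by Gasbarri [Ga]. Here the variety is a product of two lines, with one class of functions on each factor.

We first recall the two theories. We embed $\overline{\mathbb Q}$ in $\mathbb C$. For a finite family $x$ of algebraic numbers, $h(x)$ is the absolute logarithmic Weil height of the point $(1:x)$. The height of a polynomial is that of its family of coefficients. Consider series
$$f(s)=\sum_{i\ge0}a_i\frac{s^i}{i!},\qquad g(z)=\sum_{j\ge0}b_jz^j$$
with coefficients in a number field, each satisfying a linear differential equation with polynomial coefficients.

(a) $f$ is an *$E$-function* if $h(a_0,\dots,a_n)=o(n\log n)$. It is *strict* if this height is $O(n)$.

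(b) $g$ is a *$G$-function* if $h(b_0,\dots,b_n)=O(n)$.

An *$E$-system of rank $r$ over $K$* is a column $f$ of $r$ $E$-functions in $K[[s]]$ with $f'=Af$, where $A\in M_r(K(s))$. A point is *regular* if it is not a pole of $A$.

By the theorems of Siegel, Shidlovskii [Sh] and Beukers [Beu], the relations between the values of an $E$-system at a nonzero regular algebraic point are specializations of functional relations; see also [A2] and [AF]. For $G$-functions, the theorems of Galochkin [Gal], Bombieri [Bo] and the Chudnovskys [CC] concern points near the origin; see also [A1]. A typical statement is that the values at $1/b$ of algebraically independent $G$-functions satisfy no relation over $\mathbb Q$ of degree less than a small power of $\log b$.

It is conjectured that a number which is both an $E$-value and a $G$-value is algebraic, cf. [FR1]. But it is difficult to show that a given number is not an $E$-value. The two available methods use very good rational approximations, or the structure of the ring of $E$-values, which excludes numbers such as $1/(e+1)$; see [FR3]. Padé approximants mixing the exponential and the logarithm are constructed in [Ri]. For these two functions a complete answer follows from Schanuel's conjecture, a proof of which was announced by OpenAI in December 2026 (see the account in [Fe]). We do not use that conjecture, and it does not cover functions such as $J_0$ or $\mathrm{Li}_2$. We know of no earlier theorem excluding relations, with unrestricted coefficients, between general $E$-values and $G$-values.

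Two examples show what such a theorem has to take into account.

**1.1 Example.** The functions $e^s$ and $e^z$ are algebraically independent over $\mathbb C(s,z)$, but their values at $(1/b,1/b)$ are equal for every $b$; compare [Ga, §1]. So separating the variables is not enough. A proof has to use the arithmetic difference between (a) and (b).

**1.2 Example.** The $G$-function $\sqrt{1+z}$ takes a rational value at $(2b+1)/b^2$. So, for general small points, the functional relations must be allowed to have algebraic functions as coefficients.

Here is our main theorem over $\mathbb Q$ and at the points $1/b$. The general and quantitative statement is Theorem 7.1.

**1.3 Theorem.** *Let $g_1,\dots,g_l$ be $G$-functions, algebraically independent over $\mathbb C(z)$. There is a constant $c$, depending only on them, with the following property. Let $f$ be an $E$-system of rank $r$ over $\mathbb Q$, let $\alpha\in\mathbb Q^*$ be regular, and let $\Delta$ and $b$ be positive integers with*
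$$\log b\ge(2r\Delta)^{cr^2}.$$
*If $R\in\mathbb Q[U_1,\dots,U_r,V_1,\dots,V_l]$ has degree at most $\Delta$ and*
$$R\big(f(\alpha),g_1(1/b),\dots,g_l(1/b)\big)=0,$$
*then $R(f(\alpha),V)$ is the zero polynomial.*

If the entries of $f$ are algebraically independent over $\mathbb C(s)$, the Siegel–Shidlovskii theorem then gives $R=0$. As for $G$-functions alone, the degree may be as large as a power of $\log b$. The bound on $b$ depends neither on $\alpha$, nor on the height of $R$, nor on the coefficients of $f$. For instance, there is an absolute constant $b_0$ such that
$$e^\alpha+\mathrm{Li}_2(1/b),\qquad J_0(\alpha)\log(1+1/b),\qquad J_0(\alpha)\,\mathrm{Li}_2(1/b)$$
are irrational for all $b\ge b_0$ and all $\alpha\in\mathbb Q^*$. This uniformity gives the following step towards the conjecture.

**1.4 Corollary.** *Let $g$ be a transcendental $G$-function. There is a constant $c$, depending only on $g$, with the following property. Suppose that $g(1/b)=F(\alpha)$, where $b$ is a positive integer and $F\ne0$ is a strict $E$-function satisfying a homogeneous linear differential equation of order $r$. Suppose that $\alpha\ne0$ and the coefficients of $F$ lie in a number field of degree $d$. Then $\log b<(2rd)^{cr^2}$.*

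We do not prove the conjecture itself. Our bound depends on $r$ and $d$, so it does not exclude any single number $g(1/b)$ from the set of all $E$-values.

We now describe the method. In one variable the two theories do not combine, because their auxiliary polynomials of degree $n$ have heights of order $n\log n$ and $n$ respectively. We keep two variables and balance the heights by taking degree $n$ in $s$ and degree about $n\log n/\log b$ in $z$. The ratio of the two degrees then tends to infinity, which is the situation of Roth's lemma. That lemma also needs a point of large height. We obtain one by rescaling $s$ by $\prod_{p\le 2n}p^{1/(p-1)}$. This removes the factorials from the auxiliary polynomial and gives the point $\alpha$ a height of about $\log n$.

Several ingredients are borrowed. Unbalanced degrees belong to the method of Thue, Siegel, Dyson and Roth. Solutions normalized at the point of evaluation play a central role in the work of André [A2], Beukers [Beu] and Bertrand [Ber]. The dimension count of §2 is a form of Siegel's, and is close to Chudnovsky's graded Padé approximation [Ch], [FR2].

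In §2 we turn a numerical relation into an identity between functions. In §3 we prove a zero lemma in two variables. The archimedean estimates are in §4 and the height estimates in §5. We construct the auxiliary section in §6, and we state and prove the general theorem in §7.

**1.5 An application.** Let $K$ be a number field of degree $d$. Consider a system $Y'=AY$ with $A\in M_r(K[s,1/s])$. Suppose that it has a fundamental matrix $F(s)s^\Gamma$, where the entries of $F$ are $E$-functions in $K[[s]]$ and $\Gamma\in M_r(K)$ is nilpotent. Its multivalued solutions contain logarithms, so the Siegel–Shidlovskii theorem does not apply to them.

**1.6 Theorem.** *There is an absolute constant $c$ with the following property. Let $b$ be an integer with $\log b\ge(2rd)^{cr^4}$, let $\alpha\in K^*$, and put $\alpha'=(1+1/b)\alpha$. If a solution $Y$ on the segment $[\alpha,\alpha']$ takes values in $K^r$ at both ends, then $Y$ is entire.*

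*Proof:* We have $F'=AF-F\Gamma/s$. So the entries of $F(\alpha s)$ and $F(\alpha's)$ form an $E$-system of rank $2r^2$, regular at $1$. Write $Y=Fs^\Gamma u$ with $u\in\mathbb C^r$, and put $x=\log(1+1/b)$. Then
$$F(\alpha')^{-1}Y(\alpha')=e^{x\Gamma}F(\alpha)^{-1}Y(\alpha).$$
Multiply by $\det F(\alpha)\det F(\alpha')$ and apply Corollary 7.3 to each coordinate, with $g_1=\log(1+z)$ and $\Delta=2r$. The coefficient of $x$ must vanish, so $\Gamma\alpha^\Gamma u=0$. Hence $\Gamma u=0$ and $Y=Fu$. ∎

**1.7 An explicit example.** Siegel's theorem on the zeros of Bessel functions shows that the Dirichlet eigenvalues of the unit disc are transcendental. For annuli we obtain the following.

*There are absolute constants $b_0$ and $\eta>0$ such that, for every integer $b\ge b_0$, no Dirichlet eigenvalue of the plane annulus with radii $b$ and $b+1$ is algebraic of degree at most $(\log b)^\eta$. In particular all these eigenvalues are irrational.*

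*Proof:* Let $\kappa^2$ be an algebraic eigenvalue, with $\kappa>0$. For some integer $\nu\ge0$, Bessel's equation of order $\nu$ has a nonzero solution vanishing at $\alpha=\kappa b$ and at $\alpha'=\kappa(b+1)$. A basis of solutions is $J_\nu$ and $J_\nu\log s+s^{-\nu}S_\nu$, where $S_\nu$ is an $E$-function with rational coefficients. Therefore
$$J_\nu(\alpha)J_\nu(\alpha')\log(1+1/b)+\alpha'^{-\nu}J_\nu(\alpha)S_\nu(\alpha')-\alpha^{-\nu}J_\nu(\alpha')S_\nu(\alpha)=0 .$$
By Siegel's theorem $J_\nu(\alpha)J_\nu(\alpha')\neq0$. The functions $J_\nu,J_\nu',S_\nu,S_\nu'$, taken at $\alpha s$ and at $\alpha's$, form an $E$-system of rank $8$ over $\mathbb Q(\kappa)$, regular at $1$. Corollary 7.3 with $\Delta=2$ gives $\log b<(32[\mathbb Q(\kappa):\mathbb Q])^{64c}$, where $c$ is absolute. ∎

## 2 From numerical relations to functional identities

**2.1 Setting.** Fix a column $g$ of $G$-functions $g_1,\dots,g_m$ with coefficients in a number field $K_0$. We assume that they are linearly independent over $K_0(z)$ and that $g'=Bg$ with $B\in M_m(K_0(z))$.

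Write the algebraic closure of $K_0(z)$ in $K_0(z,g)$ as $K_0(z,w)$, with $w$ integral over $K_0[z]$, and let $m_0$ be its degree. Then $w\in K_0[[z]]$, and $w$ is a $G$-function by Eisenstein's theorem. Fix $\varrho\in(0,1/4]$ such that $g$ and $w$ converge for $|z|<\varrho$. We also require that $B$ has no pole, and the discriminant of $w$ no zero, in $0<|z|<\varrho$. We regard $K_0$, $w$ and $\varrho$ as depending only on $g$.

The remaining data are:

- a number field $K\supseteq K_0$, of degree $d$;
- an $E$-system $f'=Af$ of rank $r$ over $K$, and a regular point $\alpha\in K^*$;
- a real number $\delta\in(0,1]$, and a point $\xi\in K^*$ with $|\xi|\le e^{-\delta h(\xi)}$ and $|\xi|<\varrho^2$;
- positive integers $\Delta$ and $t$.

Put $\theta=(f(\alpha),g(\xi))$, $U=(U_1,\dots,U_r)$ and $V=(V_1,\dots,V_m)$. Let $\mathcal I\subset\overline{\mathbb Q}[U,V]$ be the ideal generated by the following polynomials, where $Q$ has algebraic coefficients:

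- the $Q(\alpha,U)$ such that $Q(s,f(s))=0$;
- the $Q(\xi,w(\xi),V)$ such that $Q(z,w(z),g(z))=0$.

Every element of $\mathcal I$ vanishes at $\theta$. The letter $R$ will denote an element of $K[U,V]$ of degree at most $\Delta$ in $U$ and at most $\Delta$ in $V$.

Replacing $f(s)$ by $f(\alpha s)$ changes neither $\theta$ nor $\mathcal I$. So we assume $\alpha=1$ and put $a=(1,\xi)$. Implied constants, and the meaning of "$n$ large", may depend on all the data above, but never on $R$.

Let $W_1(s)$ and $W_2(z)$ be the fundamental matrices of the two systems with $W_1(1)=I$ and $W_2(\xi)=I$. Their Taylor coefficients at $1$ and $\xi$ lie in $K$. For a suitable $\varrho_1\in(0,1]$ they are holomorphic near
$$\mathcal D=\{|s-1|\le\varrho_1,\ |z-\xi|\le|\xi|/2\}.$$
Put $N=r+m$ and $\omega=(\det W_1\det W_2)^\Delta$, and define
$$R^*(U,V)=\omega\,R(W_1^{-1}U,W_2^{-1}V).$$
The coefficients of $R^*$ are polynomials of degree at most $N\Delta$ in the entries of $W_1$ and $W_2$, and they depend linearly on $R$. The value of $R^*$ at $a$ is $R$. Since $f=W_1f(1)$ and $g=W_2g(\xi)$,
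$$R^*(f,g)=R(\theta)\,\omega.\tag{2.1.1}$$

Inside the field of meromorphic germs at $a$, consider
$$\mathbf k=K(s,z,w),\qquad \mathcal F=\mathbf k(f,g),\qquad\mathcal L=\mathbf k(W_1,W_2).$$
Write $R^*=\sum R^*_{\mu\nu}U^\mu V^\nu$ and put
$$\lambda_R=\sum f^\mu g^\nu\otimes R^*_{\mu\nu}\in\mathcal F\otimes_{\mathbf k}\mathcal L.$$

**2.2 Lemma.** *The ring $\mathcal F\otimes_{\mathbf k}\mathcal L$ is a domain. If $R\notin\mathcal I$, then $\lambda_R\ne0$.*

*Proof:* An algebraic function which is meromorphic on $\mathbb C$ is rational. Since $\mathcal F_1=K(s,f)$ lies in $K((s))$, it follows that $K(s)$ is algebraically closed in $\mathcal F_1$. Thus $\mathcal F_1$ is geometrically integral over $K(s)$. By the choice of $w$ and base change, $\mathcal F_2=K(z,g)$ is geometrically integral over $K(z,w)$.

The map $K[[s]]\otimes_KK[[z]]\to K[[s,z]]$ is injective, so $\mathcal F_1$ and $\mathcal F_2$ are linearly disjoint over $K$. Hence $\mathcal F$ is the fraction field of
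$$(\mathcal F_1\otimes_{K(s)}\mathbf k)\otimes_{\mathbf k}(\mathcal F_2\otimes_{K(z,w)}\mathbf k).\tag{2.2.1}$$
This is a tensor product of geometrically integral $\mathbf k$-algebras. So $\mathcal F$ is geometrically integral over $\mathbf k$, which gives the first assertion.

Let $\mathcal O_1$ be the local ring of $K[s]$ at $1$, and $\mathcal O_2$ that of $K[z,w]$ at $(\xi,w(\xi))$. Both are discrete valuation rings, the second because the discriminant of $w$ does not vanish at $\xi$. The polynomials in $\mathcal O_1[U]_{\le\Delta}$ which vanish at $f$ form a saturated submodule, hence a direct summand. Complete a basis of it to a basis $(Q_i)$ of $\mathcal O_1[U]_{\le\Delta}$. Construct a basis $(Q'_j)$ of $\mathcal O_2[V]_{\le\Delta}$ from $g$ in the same way. By (2.2.1), the nonzero products $Q_i(f)Q'_j(g)$ are linearly independent over $\mathbf k$.

Write $R^*=\sum c_{ij}Q_iQ'_j$. The $c_{ij}$ belong to $\mathcal L$ and are holomorphic at $a$. If $\lambda_R=0$, then $c_{ij}=0$ unless $Q_i(f)=0$ or $Q_j'(g)=0$. Evaluating at $a$ gives $R\in\mathcal I$. ∎

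A *mixed monomial of degree at most $\mu$* is a product $F(s)z^iG(z)$. Here $F\in K[[s]]$ is an $E$-function, $i\ge0$, and $G$ is a monomial of degree at most $\mu$ in $w,g_1,\dots,g_m$.

The next proposition says that, if $R\notin\mathcal I$ vanishes at $\theta$, the monomials in $W_1,W_2$ have much smaller rank over $\mathcal F$ than over $K(s,z)$.

**2.3 Proposition.** *There is a positive integer $D\le8t^4N^6\Delta^2$ with the following property. Let $y$ be the column of all monomials of degree at most $D$ in the entries of $W_1$ and $W_2$, and let $M\le(D+1)^{N^2}$ be its length. There are an integer $q\geq 0$ and a finite-dimensional $K$-space $\mathcal S\subset K[[s,z]]$, with a basis of mixed monomials of degree at most $M\Delta+m_0$, such that:*

*(a) the entries of $y$ span a space of dimension at least $2t^2q$ over $K(s,z)$;*

*(b) for every $R\notin\mathcal I$ there is an identity*
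$$\chi\,y=\Phi\,v+R(\theta)\,\Psi\,y.\tag{2.3.1}$$
*Here $v$ is a column formed by $q$ entries of $y$, and $\chi\in\mathcal S$ is nonzero. The matrices $\Phi$ and $\Psi$ have entries in $\mathcal S$. The family of all coordinates of $\chi,\Phi,\Psi$ in the basis of $\mathcal S$ has height at most $Mh(R)+O(1)$.*

*Proof:* Let $\mathcal V_j\subset\mathcal L$ be the $\mathbf k$-span of the monomials of degree at most $jN\Delta$, and let $\rho_j$ be its dimension. Then $\rho_0=1$ and $\rho_j\le(1+jN\Delta)^{N^2}$. Put $J=8t^4N^5\Delta$ and $x=J/(2t^2N^2)$. We have $x^2/2=JN\Delta$, so
$$\rho_J<e^{xN^2}=e^{J/(2t^2)}.$$
Hence some $j$ with $1\le j\le J$ satisfies $\rho_{j-1}\ge(1-1/(2t^2))\rho_j$. Take $D=jN\Delta$ and $q=\rho_j-\rho_{j-1}$. Then $\rho_j\ge2t^2q$, which proves (a).

Choose columns $u'$ and $u$ of monomials which are bases of $\mathcal V_{j-1}$ and $\mathcal V_j$. Write $y=Cu$ and $\omega u'=C'y$, where $C$ has entries in $\mathbf k$ and $C'$ has entries in $\mathbb Z$.

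Multiplication by $\lambda_R$ maps $\mathcal F\otimes\mathcal V_{j-1}$ into $\mathcal F\otimes\mathcal V_j$. Define the matrix $\Lambda$ by $\lambda_Ru'=\Lambda u$. Its entries are fixed linear forms in the coefficients of $R$. The coefficients of these forms lie in $\mathbf k[f,g]$ and have degree at most $\Delta$ in $g$. By Lemma 2.2, $\Lambda$ has rank $\rho_{j-1}$.

Apply the multiplication map from $\mathcal F\otimes_{\mathbf k}\mathcal L$ to the field of germs. By (2.1.1) we obtain
$$\Lambda u=R(\theta)\,C'y .$$
After reordering, write $\Lambda=(\Lambda_0\mid\Lambda_1)$ with $\Lambda_0$ square and $\chi=\det\Lambda_0\ne0$. Split $u$ accordingly into $u_0$ and $v$. Then
$$\chi u_0=\mathrm{adj}(\Lambda_0)\big(R(\theta)C'y-\Lambda_1v\big).$$
Together with $y=Cu$, this gives an identity of the form (2.3.1).

There are finitely many choices for the columns of $\Lambda_0$. For each choice, $\chi$ and the entries of $\Phi,\Psi$ are fixed polynomials of degree at most $M$ in the coefficients of $R$. Their coefficients lie in $\mathbf k[f,g]$ and have degree at most $M\Delta$ in $g$. The field $\mathbf k$ has the basis $1,w,\dots,w^{m_0-1}$ over $K(s,z)$. So, after multiplying the identity by one fixed nonzero element of $K[s,z]$, all these coefficients are $K$-linear combinations of finitely many mixed monomials of degree at most $M\Delta+m_0$. Let $\mathcal S$ be their span. The coordinates of $\chi,\Phi,\Psi$ are then values of fixed polynomials over $K$, of degree at most $M$, at the coefficients of $R$. This gives the height bound. ∎

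We keep $D$, $M$, $q$, $y$ and $\mathcal S$ for the rest of the paper.

## 3 Integrable connections and the Zero Lemma

The column $y$ satisfies
$$\partial_sy=\mathcal A(s)y,\qquad\partial_zy=\mathcal B(z)y,$$
where $\mathcal A\in M_M(K(s))$ and $\mathcal B\in M_M(K(z))$ have no pole at $a$. These matrices represent the derivations $X_1\mapsto AX_1$ and $X_2\mapsto BX_2$ on polynomials in two disjoint matrices of indeterminates. Hence they commute, and the system is integrable. Since $y(a)\ne0$, it has a fundamental matrix $\mathcal W$, holomorphic and invertible near $a$, whose first column is $y$.

Let $T_1\in K[s]$ and $T_2\in K[z]$ be common denominators of $\mathcal A$ and $\mathcal B$. For a row $\mathbf p\in K[s,z]^M$ put
$$\nabla_1\mathbf p=T_1(\partial_s\mathbf p+\mathbf p\mathcal A),\qquad \nabla_2\mathbf p=T_2(\partial_z\mathbf p+\mathbf p\mathcal B).$$
Then $(\nabla_1\mathbf p)\mathcal W=T_1\partial_s(\mathbf p\mathcal W)$, and similarly for $\nabla_2$. In particular $\nabla_1$ and $\nabla_2$ commute.

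**3.1 Lemma.** *Suppose that $P=\mathbf py\ne0$. There is a matrix $\Pi$ whose rows are linearly independent over $K(s,z)$ and are taken among the $\nabla_1^i\nabla_2^j\mathbf p$ with $i+j<M$, with the following property. Every maximal minor of $\Pi$ lies in the ideal of holomorphic germs at $a$ generated by the derivatives of $P$ of order less than $M$.*

*Proof:* The $K(s,z)$-spans of the rows $\nabla_1^i\nabla_2^j\mathbf p$ with $i+j\le\mu$ increase strictly with $\mu$ until they become stationary. So the span of all these rows has a basis among those with $i+j<M$. Let $\Pi$ be the matrix of such a basis, and let $\kappa$ be its rank.

The span is stable under $\nabla_1$ and $\nabla_2$. Hence
$$\partial_s(\Pi\mathcal W)=C_1\Pi\mathcal W,\qquad\partial_z(\Pi\mathcal W)=C_2\Pi\mathcal W$$
with $C_1,C_2\in M_\kappa(K(s,z))$. The columns of $\Pi\mathcal W$ are thus solutions of one system of rank $\kappa$, and their $\mathbb C$-span has dimension exactly $\kappa$.

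The first column $\Pi y$ is nonzero, because $P\neq0$. So we can write $\Pi\mathcal W=ZC$, where $C$ is constant and $Z$ is a square holomorphic matrix with first column $\Pi y$. Then $\Pi=ZC\mathcal W^{-1}$, and every maximal minor of $\Pi$ is a holomorphic multiple of $\det Z$. The entries of $\Pi y$ are of the form $(T_1\partial_s)^i(T_2\partial_z)^jP$ with $i+j<M$. Expanding $\det Z$ along its first column proves the lemma. ∎

We use the case of two variables of Roth's lemma [BG, Lemma 6.3.7].

**3.2 Theorem (Roth).** *Let $\Omega\in\overline{\mathbb Q}[x_1,x_2]$ be nonzero, with partial degrees at most $d_1,d_2$, where $d_1,d_2\ge1$. Let $\zeta\in\overline{\mathbb Q}^2$ and $0<\varepsilon\le1/2$. Suppose that*
$$d_2\le\varepsilon d_1,\qquad \min\{d_1h(\zeta_1),d_2h(\zeta_2)\}\ge\varepsilon^{-1}\big(h(\Omega)+8d_1\big).$$
*Then $\partial_1^{i_1}\partial_2^{i_2}\Omega(\zeta)\neq0$ for some $(i_1,i_2)$ with $i_1/d_1+i_2/d_2\le4\sqrt\varepsilon$.*

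From now on $n$ is an integer tending to infinity, and
$$H=n\log n,\qquad L=\lfloor H/h(\xi)\rfloor,\qquad\varepsilon=\frac1{100M^2}.$$
Notice that $n=o(L)$. A *section of level $n$* is a row
$$\mathbf p=\sum_{i<n,\ j<L}\mathbf p_{ij}\,\frac{s^i}{i!}\,z^j,\qquad\mathbf p_{ij}\in K^M .$$
We write $h^*(\mathbf p)$ for the height of the family of all entries of the $\mathbf p_{ij}$. The factorials are not counted in $h^*$.

**3.3 Theorem (Zero Lemma).** *Suppose that $h(\xi)\ge20/\varepsilon$ and that $n$ is large. Let $\mathbf p$ be a section of level $n$ with $h^*(\mathbf p)\le\varepsilon H$ and $\mathbf py\ne0$. Then the germ $\mathbf py$ does not belong to the ideal $\big((s-1)^n,(z-\xi)^L\big)$.*

*Proof:* Suppose that it does. Let $\Omega_0\in K[s,z]$ be a nonzero maximal minor of the matrix $\Pi$ of Lemma 3.1. Then
$$\Omega_0\in\big((s-1)^{n-M},(z-\xi)^{L-M}\big).\tag{3.3.1}$$
The entries of $\Pi$ have degree at most $2n$ in $s$ and at most $2L$ in $z$. Their coefficients in the basis $s^iz^j/i!$ form a family of height at most $\varepsilon H+O(\log n)$.

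Put
$$\beta=\prod_{p\le2n,\ p\text{ prime}}p^{1/(p-1)}.$$
By Mertens' estimate, $h(1/\beta)=\log\beta=\log n+O(1)$. For $i\le2n$, the number $\beta^i/i!$ is an algebraic integer, since $\mathrm{ord}_p(i!)\le i/(p-1)$. All its conjugates have modulus at most $e^\beta=e^{O(n)}$. Hence the ordinary coefficients of the entries of $\Pi(\beta x,z)$ form a family of height at most $\varepsilon H+O(n)$.

So the polynomial $\Omega(z,x)=\Omega_0(\beta x,z)$ satisfies
$$h(\Omega)\le M\varepsilon H+o(H).$$
Apply Theorem 3.2 to it, with $d_1=2ML$, $d_2=2Mn$ and $\zeta=(\xi,1/\beta)$. We have $d_2/d_1\to0$. Both $d_1h(\zeta_1)$ and $d_2h(\zeta_2)$ equal $(2M+o(1))H$. Since $L\le\varepsilon H/20$,
$$\varepsilon^{-1}\big(h(\Omega)+8d_1\big)\le\big(\tfrac95M+o(1)\big)H.$$
The hypotheses therefore hold for large $n$. We obtain a derivative which does not vanish at $\zeta$ and has weight $i_1/d_1+i_2/d_2\le2/(5M)$. By (3.3.1), every such derivative has weight at least $(1-o(1))/(2M)$. This is a contradiction. ∎

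## 4 Estimates at the archimedean place

We need a Schwarz lemma for the ideal $(s^{tn},z^{tL})$, and a way of dividing by the function $\chi$ of (2.3.1).

Give $\mathcal S\otimes_K\mathbb C$ the maximum norm $\|\cdot\|$ in the chosen basis. That basis consists of series with coefficients in $K$, so it is linearly independent over $\mathbb C$. Thus $\mathcal S\otimes_K\mathbb C$ is a space of holomorphic functions on $\mathbb C\times\{|z|<\varrho\}$. The norm of a matrix is the largest norm of its entries. For a section $\mathbf p$, let $\|\mathbf p\|$ be the largest modulus of an entry of the $\mathbf p_{ij}$.

**4.1 Lemma.** *Let $\mathbf p$ be a section of level $n$ and $\phi$ a column in $\mathcal S^M$. If $\mathbf p\phi\in(s^{tn},z^{tL})$, then*
$$\sup_{\mathcal D}|\mathbf p\phi|\le\|\mathbf p\|\,\|\phi\|\exp\big(-\delta tH/4+o(H)\big).$$

*Proof:* In a fixed mixed monomial, the coefficient of $s^iz^j/i!$ is $O(i!^{1/4}|\xi|^{-j/2})$. This follows from the definition of an $E$-function and from $|\xi|^{1/2}<\varrho$. By the product rule, the corresponding coefficient of $\mathbf p\phi$ is
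$$O\big(L\,\|\mathbf p\|\,\|\phi\|\,2^i\,i!^{1/4}\,|\xi|^{-j/2}\big).$$
On $\mathcal D$ we have $|s|\le2$ and $|z|\le2|\xi|$. Since $|\xi|\le1/16$, we also have $2|\xi|^{1/2}\le|\xi|^{1/4}\le1/2$. So it is enough to bound
$$\sum_{i\ge tn\ \text{or}\ j\ge tL}4^i\,i!^{-3/4}\,|\xi|^{j/4}.$$
The terms with $i\ge tn$ contribute at most $\exp(-3tH/4+o(H))$. Those with $j\ge tL$ contribute $O(|\xi|^{tL/4})=O(e^{-\delta tH/4})$. ∎

**4.2 Lemma.** *There is a constant $C_0\geq 1$ with the following property. Let $\chi\in\mathcal S\otimes_K\mathbb C$ be nonzero, and let $P=\sum P_{ij}(s-1)^i(z-\xi)^j$ be holomorphic near $\mathcal D$. Then*
$$|P_{ij}|\le C_0^{\,i+1}\,(4/|\xi|)^j\,\|\chi\|^{-1}\sup_{\mathcal D}|\chi P|.$$

*Proof:* We may assume $\|\chi\|=1$. Write $\chi=(s-1)^\mu\chi_1$ with $\chi_1(1,z)\not\equiv0$. Choose $r_2\in[|\xi|/4,|\xi|/2]$ such that $\chi_1(1,z)$ has no zero on $|z-\xi|=r_2$. For a small enough $r_1\in(0,\varrho_1]$, the function $\chi$ has no zero on the torus $|s-1|=r_1$, $|z-\xi|=r_2$.

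On this torus, all functions close enough to $\chi$ are bounded below in modulus by one positive constant. Cauchy's inequality on the torus gives the assertion for all of them, with one value of $C_0$. The unit sphere of $\mathcal S\otimes_K\mathbb C$ is compact, so finitely many such neighbourhoods cover it. ∎

## 5 Heights of the Taylor coefficients

Let $T\in K_0[z]$ be the least common denominator of the entries of $B$. Define $B_0=I$ and $B_{j+1}=B_j'+B_jB$, and put $G_j=T^jB_j/j!$. The following result is proved in [CC]; see also [DGS, Theorem VIII.1.5].

**5.1 Theorem (Chudnovsky).** *Suppose that the system $Y'=BY$ has a solution whose entries are $G$-functions, linearly independent over $K_0(z)$. Then the coefficients of $G_0,\dots,G_L$ have a common denominator of size $e^{O(L)}$.*

The recurrence
$$(j+1)G_{j+1}=TG_j'-jT'G_j+G_j\,TB$$
shows that $G_j$ has polynomial entries of degree $O(j)$. It also shows that all conjugates of their coefficients are $e^{O(j)}$. So there is a constant $c_1\ge1$, depending only on $g$, such that for every $j\ge1$:

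- $\deg G_j\le c_1j$;
- the coefficients of $G_0,\dots,G_j$ form a family of height at most $c_1j$;
- the Taylor coefficients at $0$, of order less than $j$, of $w,g_1,\dots,g_m$ form a family of height at most $c_1j$.

**5.2 Proposition.** *There is a constant $\gamma>0$, depending only on $g$, with the following property. Suppose that $h(\xi)\ge D$. Then the coefficients of $(s-1)^i(z-\xi)^j$ in the entries of $y$, for $i<n$ and $j<L$, form a family of height at most $(\gamma+1+o(1))H$.*

*Proof:* Each entry of $y$ is the product of a monomial in $W_1(s)$ and a monomial in $W_2(z)$. So we may treat the two kinds separately and add the heights.

Since $1$ is regular for $A$, there is a positive integer $\mu$ such that $\mu^iW_1^{(i)}(1)$ has integral entries for all $i$. By Leibniz's rule, the same holds for the monomials in $W_1$. Their Taylor coefficients of order less than $n$ thus have the common denominator $\mu^nn!$. The conjugate series solve the conjugate systems, so they converge. Hence all conjugates of these coefficients are $e^{O(n)}$. This part has height at most $H+O(n)$.

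The coefficient of $(z-\xi)^j$ in $W_2$ is $T(\xi)^{-j}G_j(\xi)$. In a monomial of degree at most $D$ in $W_2$, it is therefore $T(\xi)^{-j}Q(\xi)$. Here $Q$ is a sum of products of at most $D$ entries of matrices $G_{j_1},G_{j_2},\dots$ with $j_1+j_2+\dots=j$. For $j<L$, these polynomials $Q$ have degree at most $c_1L$, and their coefficients form a family of height at most $c_1DL+O(\log L)$. This part has height at most
$$c_1DL+c_1Lh(\xi)+Lh(T(\xi))+O(\log L).$$
Since $h(\xi)\ge D\ge1$, this is at most $\gamma Lh(\xi)+o(H)$, with $\gamma$ depending only on $c_1$ and $T$. ∎

## 6 The auxiliary section

We use Siegel's lemma in the following form [BG, §2.9]. Consider a homogeneous linear system over $K$ with $\nu$ unknowns and at most $\nu/2$ equations, whose coefficients form a family of height $h_0$. It has a nonzero solution in $K^\nu$ of height at most $h_0+\frac12\log\nu+c(K)$. (Scale the solution so that one coordinate is $1$.)

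Put $\tau=c_1(M\Delta+m_0)$.

**6.1 Proposition.** *Suppose that $h(\xi)\ge3t\tau/\varepsilon$ and that $n$ is large. Let $R\notin\mathcal I$ satisfy $3Mh(R)\le\varepsilon H$, and let $\Phi$ be as in Proposition 2.3. There is a section $\mathbf p$ of level $n$ such that:*

*(a) $h^*(\mathbf p)\le\varepsilon H$;*

*(b) $\mathbf py\neq0$;*

*(c) every entry of $\mathbf p\Phi$ belongs to $(s^{tn},z^{tL})$.*

*Proof:* Choose a maximal set of entries of $y$ which are linearly independent over $K(s,z)$. We require $\mathbf p$ to vanish outside the corresponding positions. Then (b) holds as soon as $\mathbf p\ne0$. By Proposition 2.3 (a), there are at least $2t^2qnL$ unknowns. Condition (c) consists of $t^2qnL$ linear equations.

Write $\Phi=\sum\Phi_{ij}s^iz^j/i!$. The equations are
$$\sum_{i'\le i,\ j'\le j}\binom i{i'}\mathbf p_{i'j'}\Phi_{i-i',\,j-j'}=0\qquad(i<tn,\ j<tL).$$
The height of their coefficients is at most the sum of the following contributions:

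- $O(n)$ from the binomial coefficients;
- $Mh(R)+O(1)$ from the coordinates of $\Phi$;
- $o(H)$ from the finitely many $E$-functions in the basis of $\mathcal S$;
- $\tau tL+O(\log L)$ from the monomials in $w,g_1,\dots,g_m$ in that basis.

By hypothesis, $Mh(R)$ and $\tau tL$ are both at most $\varepsilon H/3$. Siegel's lemma gives a nonzero solution with $h^*(\mathbf p)\le\frac23\varepsilon H+o(H)$. ∎

The coefficients of the $E$-functions enter only through the term $o(H)$. This is the reason for the uniformity of the main theorem.

## 7 Proof of the main theorem

**7.1 Theorem.** *Let $g$ be as in 2.1. There is a constant $c$, depending only on $g$, with the following property.*

*Let $K\supseteq K_0$ be a number field of degree $d$, let $f$ be an $E$-system of rank $r$ over $K$, and let $\alpha\in K^*$ be regular. Let $\Delta$ be a positive integer, let $0<\delta\le1$, and put*
$$\Theta=(2rd\Delta/\delta)^{cr^2}.$$
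*Let $\xi\in K^*$ satisfy*
$$|\xi|\le e^{-\delta h(\xi)},\qquad h(\xi)\ge\Theta .$$
*Let $\mathcal I$ be the ideal of specialized functional relations defined in 2.1. Then there is $C>0$, independent of $R$, such that*
$$|R(f(\alpha),g(\xi))|\ge Ce^{-\Theta h(R)}$$
*for every $R\in K[U,V]\setminus\mathcal I$ of degree at most $\Delta$ in $U$ and at most $\Delta$ in $V$.*

*In particular, a polynomial over $K$ of these degrees vanishes at $(f(\alpha),g(\xi))$ if and only if it belongs to $\mathcal I$.*

**7.2 Remark.** Taking $g=1$ and $\xi=1/b$ with $b\to\infty$, we recover the inhomogeneous form of Beukers' lifting theorem. Taking $f=1$, we recover a theorem of Galochkin–Bombieri type, with weaker constants than the known ones.

*Proof of Theorem 7.1:* Take $t=\lceil4(\gamma+9)d/\delta\rceil$. Recall that
$$D\le8t^4(r+m)^6\Delta^2,\qquad M\le(D+1)^{(r+m)^2}.$$
In view of these bounds, we can choose $c$, depending only on $g$, so that
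$$\Theta\ge\max\Big\{\frac3\delta\log\frac1\varrho,\ D,\ \frac{20}\varepsilon,\ \frac{3t\tau}\varepsilon,\ \frac{6tM}\varepsilon\Big\}.$$
The first term gives $|\xi|<\varrho^2$, so we are in the setting of 2.1. The next three give the hypotheses on $h(\xi)$ in 5.2, 3.3 and 6.1.

We claim that there is $n_0\geq 3$, independent of $R$, such that
$$|R(\theta)|>e^{-tH}\quad\text{whenever}\quad n\ge n_0,\quad R\notin\mathcal I,\quad 3Mh(R)\le\varepsilon H.\tag{7.1.1}$$

Let $n$ be large, let $R$ satisfy these conditions, and suppose that $|R(\theta)|\le e^{-tH}$. Take $\chi,\Phi,\Psi,v$ from Proposition 2.3 and $\mathbf p$ from Proposition 6.1. Put
$$P=\mathbf py=\sum P_{ij}(s-1)^i(z-\xi)^j,\qquad P_{ij}\in K.$$
Fix $i<n$ and $j<L$. We bound the modulus and the height of $P_{ij}$.

*The modulus.* The coefficients $\mathbf p_{i'j'}$ have height at most $\varepsilon H$, and so do the coordinates of $\chi,\Phi,\Psi$. A nonzero $x\in K$ satisfies Liouville's inequality $|\log|x||\le dh(x)$. Hence each of $\|\mathbf p\|$, $\|\Phi\|$, $\|\Psi\|$ and $\|\chi\|^{-1}$ is at most $e^{d\varepsilon H}$.

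By (2.3.1),
$$\chi P=(\mathbf p\Phi)v+R(\theta)\,\mathbf p\Psi y .$$
Lemma 4.1 bounds the first term on $\mathcal D$. The second is $O(e^{-tH}\|\mathbf p\|\,\|\Psi\|)$ there. As $3\varepsilon\le1$, we get
$$\|\chi\|^{-1}\sup_{\mathcal D}|\chi P|\le\exp\big((d-\delta t/4+o(1))H\big).$$
Moreover $L\log(4/|\xi|)\le2dLh(\xi)\le2dH$. Lemma 4.2 and the choice of $t$ now give
$$|P_{ij}|\le\exp\big((3d-\delta t/4+o(1))H\big)\le\exp\big(-d(\gamma+6)H+o(H)\big).\tag{7.1.2}$$

*The height.* The Taylor coefficients of $\mathbf p$ at $a$ form a family of height at most
$$h^*(\mathbf p)+\log n!+Lh(\xi)+(n+L)\log2+O(\log n)\le(4+o(1))H.$$
Together with Proposition 5.2, this gives
$$h(P_{ij})\le(\gamma+5+o(1))H.\tag{7.1.3}$$

The error terms are uniform in $i$, $j$ and $R$. For large $n$, (7.1.2), (7.1.3) and Liouville's inequality force $P_{ij}=0$ for all $i<n$ and $j<L$. So $P$ lies in $\big((s-1)^n,(z-\xi)^L\big)$. But $P\ne0$ and $h^*(\mathbf p)\le\varepsilon H$, which contradicts the Zero Lemma. This proves (7.1.1).

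Given $R\notin\mathcal I$, let $n$ be the least integer $\ge n_0$ with $\varepsilon H\ge3Mh(R)$. Then $H\le6Mh(R)/\varepsilon+n_0\log n_0$. The theorem follows from (7.1.1), with $C=n_0^{-tn_0}$. ∎

**7.3 Corollary.** *Let $g_1,\dots,g_l$ be $G$-functions, algebraically independent over $\mathbb C(z)$. There is a constant $c$, depending only on them, with the following property. Let $K$ be any number field, and let $f,\alpha,\Delta,\delta,\Theta,\xi$ be as in Theorem 7.1. Let $R\in K[U,V_1,\dots,V_l]$ have degree at most $\Delta$ in each group of variables, and suppose that $R(f(\alpha),V)$ is not the zero polynomial. Then*
$$|R(f(\alpha),g_1(\xi),\dots,g_l(\xi))|\ge Ce^{-\Theta h(R)},$$
*where $C>0$ is independent of $R$.*

*Proof:* Let $K_0$ be a number field containing the coefficients of $g_1,\dots,g_l$. Adjoin some derivatives of these functions to obtain a basis $g=(g_1,\dots,g_m)$ of the $K_0(z)$-space spanned by all their derivatives. This $g$ is as in 2.1. Replacing $K$ by $KK_0$ multiplies $d$ by at most $[K_0:\mathbb Q]$, which we absorb in $c$.

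The morphism
$$\mathrm{Spec}\,\overline{\mathbb Q}[z,w,g]\longrightarrow\mathrm{Spec}\,\overline{\mathbb Q}[z,w]\times\mathbb A^l$$
given by $g_1,\dots,g_l$ is dominant, so its image contains a dense open set. Hence, over all but finitely many points of the curve $\mathrm{Spec}\,\overline{\mathbb Q}[z,w]$, the fibre dominates $\mathbb A^l$. By increasing $c$, we ensure that $(\xi,w(\xi))$ is not one of the exceptional points.

If $R$ belonged to $\mathcal I$, the polynomial $R(f(\alpha),V)$ would vanish on the fibre over $(\xi,w(\xi))$, and so it would be zero. Thus $R\notin\mathcal I$, and Theorem 7.1 applies. ∎

Theorem 1.3 is the case $K=\mathbb Q$, $\xi=1/b$, $\delta=1$.

*Proof of Corollary 1.4:* Let $K$ be the given number field. The point $\alpha$ may be singular for the equation of $F$, so we first change the system. Let $\mathcal N$ be the $K(s)$-space spanned by $F$ and its derivatives. Its dimension is at most $r$.

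We use [Beu, Theorem 1.5]. It states that an $E$-system whose entries are strict and linearly independent over $\overline{\mathbb Q}(s)$ is the product of a square matrix over $\overline{\mathbb Q}[s]$ and an $E$-system $(F_i)$ whose matrix has entries in $\overline{\mathbb Q}[s,1/s]$. Apply it to a basis $F,F',\dots$ of $\mathcal N$.

Choose a finite extension of $K$ containing all the coefficients involved, with a $K$-basis $\eta_1=1,\eta_2,\dots$. Write $F_i=\sum_j\eta_jF_{ij}$ with $F_{ij}\in K[[s]]$. The $F_{ij}$ are $E$-functions and belong to $\mathcal N$. Comparing components shows that the $K[s,1/s]$-module which they generate contains $F$ and is stable under differentiation.

This module is free of rank at most $r$. After multiplication by a power of $s$, a basis $f$ of it is an $E$-system over $K$ for which every nonzero point is regular. We have $F(\alpha)=\sum x_if_i(\alpha)$ with $x_i\in K$. If $\log b\ge(2rd)^{cr^2}$, Corollary 7.3 applied to $R=V_1-\sum x_iU_i$ shows that $g(1/b)\ne F(\alpha)$. ∎
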